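# Cutoff and near-logarithmic mixing for the ax+b chain modulo every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Markov chain $x_{n+1}=ax_n+b_n$. Over every large finite field, we prove that almost every multiplier $a$ gives total variation cutoff at the entropic time. Breuillard and Varjú had proved this for most prime fields, assuming the Riemann hypothesis for all Dedekind zeta functions. The same method proves cutoff for the Chung–Diaconis–Graham process for almost all moduli with no entropy hypothesis, as Eberhard and Varjú conjectured. By a second method we determine the mixing time for every prime $p$ and every multiplier, up to a power of $\log\log p$. This improves Konyagin's bound $(\log p)^{2+o(1)}$ to $(\log p)^{1+o(1)}$, and shows that Lehmer's conjecture is equivalent to a logarithmic diameter bound.

## 1. Introduction

Let $G$ be a finite abelian group, $a$ an automorphism of $G$, and $b_0,b_1,\dots$ independent elements of $G$ with law $\mu$. Up to a translation, the chain $x_{n+1}=ax_n+b_n$ has at time $n$ the law of $\sum_{i<n}a^ib_i$. Let $\Delta(n)$ be the total variation distance of this law from uniform. It is nonincreasing in $n$. Put $T(\varepsilon)=\min\{n:\Delta(n)\le\varepsilon\}$. Let $T_\infty(\varepsilon)\ge T(\varepsilon)$ be the first time at which every probability is within $\varepsilon/|G|$ of $1/|G|$. We write $H$ for Shannon entropy and $\varphi$ for Euler's function.

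### 1.1 Previous results

To my knowledge, the best previous results on the three main questions about this chain are as follows.

**A typical multiplier.** Breuillard and Varjú [BV] proved cutoff at time $\log p/H(\mu)$ for most primes $p$ and most $a\in\mathbb F_p^\times$, assuming the Riemann hypothesis for all Dedekind zeta functions. Unconditionally, for most $a$, they obtained the bound $O(\log p\log\log p)$ for all primes. They also obtained a non-sharp $O(\log p)$ bound for most primes, in a logarithmic sense.

Kogler [Kog] has since proved unconditionally that random $0,1$ polynomials are irreducible with high probability. The Riemann hypothesis for Dirichlet $L$-functions has also been announced (see [Ba]). However, the cutoff argument of [BV] counts prime ideals in non-abelian fields, and it requires an average over $p$.

**A fixed multiplier and a typical modulus.** Fix an integer $a\ge2$ and a finitely supported $\mu$ on $\mathbb Z$, and let $G=\mathbb Z/q\mathbb Z$. This is the process of Chung, Diaconis and Graham [CDG]. Define
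$$h=\lim_{n\to\infty}\frac1nH\Big(\sum_{i<n}a^ib_i\Big),\tag{1.1}$$
where the sum is taken in $\mathbb Z$. Eberhard and Varjú [EV] proved cutoff at $\log q/h$ for almost all $q$ when $h>\frac12\log a$. They conjectured that this hypothesis is unnecessary. Without it, they obtained the bound $(2+o(1))\log q/h$ for most primes $q$, in a logarithmic sense.

**Every multiplier.** Suppose $a\in\mathbb F_p^\times$ has order at least $C\log p\log\log\log p$. Konyagin's estimates of 1992 [Ko] give mixing time $(\log p)^{2+o(1)}$, as observed by Bukh, Harper, Helfgott and Lindenstrauss (see [BV, §2]). An $O(\log p)$ bound would imply Lehmer's conjecture [BV, BV2]. Breuillard and Varjú leave the converse open. They remark that even Lehmer's conjecture does not seem to improve the exponent $2$ [BV, §7.4].

### 1.2 New results

All four theorems below are unconditional.

**Theorem 1 (cutoff over every finite field).** For every $\kappa>0$ there are $C$ and $q_0$ such that the following holds. Let $q\ge q_0$ be any prime power, and put $\ell=\log\log q$. Let $\mu$ be a probability measure on $\mathbb F_q$ with at least two atoms, all of mass at least $\kappa$. Then, for all but at most $qe^{-\ell^3/3}$ multipliers $a\in\mathbb F_q^\times$,
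$$\Big|T(\varepsilon)-\frac{\log q}{H(\mu)}\Big|\le C\,\frac{\log q}{\ell^{1/3}}\qquad\text{whenever }\ \frac1\ell\le\varepsilon\le1-\frac1\ell .$$

**Theorem 2 (the Eberhard–Varjú conjecture).** Fix an integer $a\ge2$ and a probability measure $\mu$ on $\mathbb Z$ with finite support $S$ and $\gcd(S-S)=1$. There is a set $\mathcal Q$ of moduli such that, for every $\varepsilon\in(0,1)$,
$$T(\varepsilon)=(1+o(1))\frac{\log q}{h}\qquad(q\to\infty,\ q\in\mathcal Q).$$
The set $\mathcal Q$ contains almost all primes and almost all integers coprime to $a$, both in natural density.

Write $M(Q)$ for the Mahler measure of $Q\in\mathbb Z[x]$, and put
$$\mathfrak m_p=\min\{\log M(Q):\ \deg Q\le\log p,\ M(Q)>1\}.$$
By Dobrowolski's theorem [Do], $(\log\log p)^{-3}\ll\mathfrak m_p\le\log2$. Lehmer's conjecture is the statement that $\inf_p\mathfrak m_p>0$.

**Theorem 3 (every prime and every multiplier).** Let $p\ge5$ be prime, and let $a\in\mathbb F_p^\times$ have order $r$.

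(a) Let $\mu$ be any probability measure on $\mathbb F_p$ other than a point mass, and let $0<\varepsilon\le\frac12$. With an absolute implied constant,
$$T_\infty(\varepsilon)\ll\frac{\log(1/\varepsilon)}{1-\|\mu\|_2^2}\;p^{2/\varphi(r)}\min\Big(r,\frac{\log p}{\mathfrak m_p}\Big)(\log\log p)^2 .$$

(b) Let $\mu$ be a fixed finitely supported measure on $\mathbb Z$ other than a point mass. For all large $p$ and all $a$,
$$\frac1{\log\log p}\ \ll_\mu\ \frac{T(1/2)}{p^{2/\varphi(r)}\min(r,\log p)}\ \ll_\mu\ (\log\log p)^5 .$$

In particular, every multiplier of order at least $\log p$ mixes in time $\log p\,(\log\log p)^{O(1)}$.

Taking $\mu$ uniform on $\{0,1\}$ gives a result on Waring's problem modulo $p$, which was Konyagin's original subject:

> If $\Gamma\le\mathbb F_p^\times$ and $|\Gamma|\ge\log p$, then every residue is a sum of at most $\log p\,(\log\log p)^{O(1)}$ elements of $\Gamma$.

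The exponent of $\log p$ in [Ko] is $2+o(1)$. Counting shows that the exponent $1$ is optimal when $|\Gamma|=(\log p)^{O(1)}$.

**Theorem 4.** The following are equivalent.

1. Lehmer's conjecture holds.
2. There is a constant $C$ such that, for every prime $p\ge 5$ and every $a\in\mathbb F_p^\times$ whose order $r$ satisfies $\varphi(r)\ge\log p$, the graph on $\mathbb F_p$ with edges $\{y,y+1\}$ and $\{y,ay\}$ has diameter at most $C\log p$.

Two limitations should be stated. The window in Theorem 1 is wider than the conditional window $O(\sqrt{\log p})$ of [BV]. Theorem 4 concerns the diameter, and I do not prove that Lehmer's conjecture implies mixing in $O(\log p)$ steps.

### 1.3 Methods and credit

The root count of [BV] shows that, just after the entropic time, the chain lacks only $(\log\log q)^{O(1)}$ of the maximal entropy. The difficulty is to remove this small deficit. Theorem 5 does so by sprinkling: if the deficit stays small when a few increments are deleted at random, then the full chain is mixed.

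The plan is modelled on sharp threshold arguments in coding theory [K+, PSW] and on Salez's use of entropy production [Sa]. The proof draws on ideas from noise sensitivity [BKS] and ends with the argument behind Chang's lemma [Ch].

For Theorems 3 and 4, we show that the Stuhler–Grayson filtration [St, Gr] of the lattice of relations among $1,a,\dots,a^{n-1}$ is compatible with multiplication by $x$. This reduces the stability of that lattice to a bound on a single Mahler measure. We then apply the reverse Minkowski theorem of Regev and Stephens-Davidowitz [RS].

## 2. A sprinkling criterion

Let $S$ be the support of $\mu$. Translating the increments only translates the chain, so we may assume $0\in S$. Write $[n]=\{0,\dots,n-1\}$. For a finite set $I$ of indices, put
$$X_I=\sum_{i\in I}a^ib_i,\qquad D(I)=\log|G|-H(X_I)\ge0 .$$
The deficit $D(I)$ decreases as $I$ grows. Let $D_n(t)$ be its mean when $I$ contains each element of $[n]$ independently with probability $t$.

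Characters are homomorphisms $\xi:G\to\mathbb R/\mathbb Z$. We write $\xi a^j$ for $\xi\circ a^j$, and $e(s)=e^{2\pi is}$. A list of characters is *dissociated* if no nontrivial combination of them with coefficients in $\{0,\pm1\}$ vanishes.

**Theorem 5.** Suppose every atom of $\mu$ has mass at least $\kappa$, and let $n\ge n_0(\kappa)$. Put
$$L=\log n,\qquad\delta=L^{-1/3},\qquad m=\lfloor n^{1/4}\rfloor .$$
Assume the following.

**(H1)** $D_n(1-2\delta)\le L^3$.

**(H2)** If $\xi\neq0$ and $\sum_{i<n}\sum_{\beta\in S}\|\xi(a^i\beta)\|_{\mathbb R/\mathbb Z}^2\le m$, then $\xi,\xi a,\dots,\xi a^{m-1}$ are dissociated.

Then $\Delta(n')\le L^{-3/2}$ for all $n'\ge n+\sqrt n$.

The proof has two parts. Lemmas 6–10 show that the frequencies responsible for any failure to mix lie near a subspace of dimension $n^{o(1)}$. We then show that these frequencies are almost invariant under $a$, which (H2) rules out.

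Throughout this section, implied constants and $o(1)$ terms depend only on $\kappa$. Note that $|S|\le1/\kappa$. Densities and $L^2$ norms on $G$ refer to the uniform probability measure. For densities $f,f'$ we use the standard inequalities
$$\|f-f'\|_1^2\le2\,\mathrm{KL}(f\|f'),\qquad\|\sqrt f-\sqrt{f'}\|_2^2\le\mathrm{KL}(f\|f'),\qquad\tfrac14\|f-1\|_1^2\le1-(\mathbb E\sqrt f)^2.\tag{2.1}$$
We also set
$$k=\lceil L^{2/5}\rceil,\qquad\eta=\exp(-L^{1/2}).$$

### 2.1 The information matrix

The $m$ nonnegative numbers $D([n+jm])-D([n+(j+1)m])$, for $0\le j<m$, have sum at most $D([n])\le L^3$. Hence some $N\in[n,n+\sqrt n]$ satisfies
$$H(X_{[N+m]})-H(X_{[N]})\le L^3/m.\tag{2.2}$$
It suffices to bound $\Delta(N)$.

We have $D_N(1-2\delta)\le L^3$. By the mean value theorem, there is $t\in(1-2\delta,1-\delta)$ with $-D_N'(t)\le L^3/\delta$. Note that $t\ge\frac12$ and $t^k\le\exp(-L^{1/15})$.

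Put $X=X_{[N]}$ and $b=(b_i)_{i<N}$. Let $I\subset[N]$ be a random set of density $t$, independent of $b$. Let $\Pi$ denote conditional expectation given $X$. Let $\mathcal G$ be the $\sigma$-field generated by $I$, $X_I$ and $(b_i)_{i\notin I}$. Since $X$ is $\mathcal G$-measurable, every function $Z$ of $(I,b)$ satisfies
$$\Pi\,\mathbb E[Z\mid b]=\Pi Z=\Pi\,\mathbb E[Z\mid\mathcal G].\tag{2.3}$$

Let $\mathcal U_i$ be the space of real mean-zero functions of $b_i$, and let $\mathcal U=\bigoplus_{i<N}\mathcal U_i$. Fix an orthonormal basis $(\chi_\alpha)$ of $\mathcal U$ with $\chi_\alpha\in\mathcal U_{i(\alpha)}$. The products $\chi_{\alpha_1}\cdots\chi_{\alpha_l}$ with $i(\alpha_1)<\dots<i(\alpha_l)$ form an orthonormal basis for the functions of $b$. We call $l$ the *degree* of such a product.

For $u=\sum_iu_i\in\mathcal U$, put
$$u_I=\sum_{i\in I}u_i,\qquad F_u=\mathbb E[u_I\mid\mathcal G],\qquad J(u)=\mathbb EF_u^2 .$$
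By independence, $F_u$ is a function of $(I,X_I)$ alone. The quadratic form $J$ is positive semidefinite. Let $\tau_i$ be the trace of its restriction to $\mathcal U_i$.

**Lemma 6.** $\operatorname{tr}J=\sum_i\tau_i\le L^4$.

*Proof.* Fix $I$ and $i\in I$. Let $\pi$ be the conditional law of $b_i$ given $X_I$. By Parseval's identity and (2.1),
$$\sum_{\alpha:\,i(\alpha)=i}\mathbb E[\chi_\alpha\mid X_I]^2=\sum_{\beta\in S}\frac{(\pi(\beta)-\mu(\beta))^2}{\mu(\beta)}\le\frac2\kappa\,\mathrm{KL}(\pi\|\mu).$$
The mean of $\mathrm{KL}(\pi\|\mu)$ is the mutual information of $b_i$ and $X_I$. This equals $D(I\setminus\{i\})-D(I)$. Differentiating the polynomial $D_N$ gives
$$\mathbb E\sum_{i\in I}\big(D(I\setminus\{i\})-D(I)\big)=-tD_N'(t).$$
Hence $\operatorname{tr}J\le2L^3/(\kappa\delta)\le L^4$. ∎

### 2.2 Approximate low rank

**Lemma 7.** For each $u\in\mathcal U$, there is a function $\phi_u$ of degree at most $k$ with
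$$\|\phi_u\|_2^2\le4J(u),\qquad\|\Pi u-\Pi\phi_u\|_2^2\le4t^kJ(u).$$

*Proof.* Put $\bar F=\mathbb E[F_u\mid b]$. Since $\mathbb E[u_I\mid b]=tu$, two applications of (2.3) give $t\Pi u=\Pi F_u=\Pi\bar F$. Split $\bar F=\bar F_\le+\bar F_>$ into the parts of degree at most $k$ and greater than $k$.

Conditioning on $I$ and $b_I=(b_i)_{i\in I}$ preserves a basis product if all its coordinates lie in $I$, and annihilates it otherwise. Therefore
$$\|\mathbb E[\bar F_>\mid I,b_I]\|_2^2\le t^k\|\bar F_>\|_2^2 .$$
Since $F_u$ is a function of $(I,b_I)$,
$$\|\bar F_>\|_2^2=\mathbb E[F_u\bar F_>]\le J(u)^{1/2}\,t^{k/2}\,\|\bar F_>\|_2 .$$
Take $\phi_u=\bar F_\le/t$. ∎

**Lemma 8.** There is a space $\mathcal E$ of real functions of $X$, of dimension at most $n^{o(1)}$, such that
$$\operatorname{dist}(\Pi\phi,\mathcal E)\le\eta^{1/3}\|\phi\|_2$$
for every $\phi$ of degree at most $k$.

*Proof.* Let $\mathcal V\subset\mathcal U$ be spanned by the eigenvectors of $J$ with eigenvalue greater than $\eta$. By Lemma 6, $\dim\mathcal V\le L^4/\eta$.

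For $1\le l\le k$ and a tensor $A\in\mathcal U^{\otimes l}$, put
$$\mathcal P(A)=\sum A_{\alpha_1\dots\alpha_l}\,\chi_{\alpha_1}\cdots\chi_{\alpha_l},$$
where the sum is over tuples with $i(\alpha_1),\dots,i(\alpha_l)$ distinct. Permuting the tensor factors of $A$ does not change $\mathcal P(A)$. Every homogeneous $\phi$ of degree $l$ equals $\mathcal P(A)$ for some $A$ with $\|A\|=\|\phi\|_2$.

Suppose first that $A\in\mathcal V^\perp\otimes\mathcal U^{\otimes(l-1)}$. Let $Z$ be the sum defining $\mathcal P(A)$, restricted to the tuples with $i(\alpha_1)\in I$ and $i(\alpha_2),\dots,i(\alpha_l)\notin I$. Then
$$\mathbb E[Z\mid b]=t(1-t)^{l-1}\mathcal P(A).$$
For $\gamma=(\alpha_2,\dots,\alpha_l)$, write $\chi_\gamma=\chi_{\alpha_2}\cdots\chi_{\alpha_l}$ and $u^\gamma=\sum_\alpha A_{\alpha\gamma}\chi_\alpha\in\mathcal V^\perp$. Then
$$\mathbb E[Z\mid\mathcal G]=\sum_\gamma\chi_\gamma F_{u^\gamma},$$
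where $\gamma$ runs over the tuples whose coordinates are distinct and outside $I$.

Given $(I,b_I)$, these $\chi_\gamma$ are orthonormal, except that each one occurs $(l-1)!$ times. By Cauchy–Schwarz,
$$\|\mathbb E[Z\mid\mathcal G]\|_2^2\le(l-1)!\sum_\gamma J(u^\gamma)\le k!\,\eta\,\|A\|^2 .$$
Using (2.3) and $1-t\ge\delta$, we obtain
$$\|\Pi\mathcal P(A)\|_2^2\le4\,k!\,\delta^{-2k}\eta\,\|A\|^2.\tag{2.4}$$
By symmetry, (2.4) holds whichever tensor factor lies in $\mathcal V^\perp$.

Now let $A$ be arbitrary, and let $P$ be the orthogonal projection onto $\mathcal V$. We have
$$A-P^{\otimes l}A=\sum_{j=1}^l\big(P^{\otimes(j-1)}\otimes(1-P)\otimes1^{\otimes(l-j)}\big)A,$$
and (2.4) applies to each term. Let $\mathcal E$ be spanned by the constants and the spaces $\Pi\mathcal P(\mathcal V^{\otimes l})$ for $l\le k$. Then
$$\operatorname{dist}(\Pi\phi,\mathcal E)\le k^2\big(4\,k!\,\delta^{-2k}\eta\big)^{1/2}\|\phi\|_2\le\eta^{1/3}\|\phi\|_2,$$
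because $k\log L=o(L^{1/2})$. Finally,
$$\dim\mathcal E\le(k+1)(L^4/\eta)^k=\exp\big(O(L^{9/10})\big)=n^{o(1)}.\qquad∎$$

Let $f$ be the density of $X$. For $i<N$ and $\beta\in S$, let $f_{i\beta}$ be the density of $X$ given $b_i=\beta$. Put
$$g=\sqrt f,\qquad w_{i\beta}=\sqrt{f_{i\beta}}-g .$$
Write $\psi(z)=\min(|z|,|z|^2)$. For all complex $z,z'$,
$$\psi(z)\le2|z-z'|+4|z'|^2.\tag{2.5}$$
Indeed, $|z|\le2|z-z'|$ or $|z|\le2|z'|$.

**Lemma 9.** We have $\sum_{i,\beta}\|w_{i\beta}\|_2^2\ll L^4$. Moreover, there is a space $\mathcal E'$ of real functions on $G$, of dimension at most $n^{o(1)}$, with
$$\sum_{i,\beta}\operatorname{dist}(w_{i\beta},\mathcal E')^2\le L^{-10}.$$

*Proof.* Multiplication by $g$ is an isometry from the functions of $X$ into $L^2(G)$.

Fix $i$ and $\beta$. Let $u=\mathbf 1_{b_i=\beta}/\mu(\beta)-1\in\mathcal U_i$, so that $J(u)\le\tau_i/\kappa$. Put $\rho=\Pi u$ and $\rho'=\Pi\phi_u$. By Bayes' rule, $f_{i\beta}=(1+\rho)f$. Hence $w_{i\beta}=gs$, where $s=\sqrt{1+\rho}-1$.

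From $\rho=s(s+2)$ and $s\ge-1$ we get $s^2\le\psi(\rho)$ and $s-\rho/2=-s^2/2$. In particular, Lemma 7 gives $\|w_{i\beta}\|_2^2\le\|\rho\|_2^2\ll\tau_i$. This proves the first claim.

By (2.5),
$$|s-\rho'/2|\ll|\rho-\rho'|+|\rho'|^2 .$$
The Bonami inequality for product spaces [OD, Ch. 10] states that $\|\phi\|_4\le C_\kappa^k\|\phi\|_2$ for every $\phi$ of degree at most $k$. Since $\Pi$ is a contraction on $L^4$, it follows that $\|\rho'\|_4^4\le e^{O(k)}\tau_i^2$. Lemmas 7 and 8 now give
$$\operatorname{dist}(w_{i\beta},g\mathcal E)^2\ll\big(t^k+e^{O(k)}\tau_i+\eta^{2/3}\big)\tau_i .$$

If $\tau_i\le\eta$, the bracket is $O(\exp(-L^{1/15}))$. By Lemma 6, these indices contribute at most $L^{-10}$ in total. There are at most $L^4/\eta$ other indices $i$. Adjoin their functions $w_{i\beta}$ to $g\mathcal E$ to obtain $\mathcal E'$. ∎

### 2.3 The frequencies

Put $\hat g(\xi)=\mathbb E_{y\in G}\,g(y)e(\xi(y))$. Then $\sigma(\xi)=|\hat g(\xi)|^2$ is a probability measure on the characters. Let $x(\xi)\in\mathbb R^{[N]\times S}$ be the vector whose $(i,\beta)$ entry is the representative of $\xi(a^i\beta)$ in $(-\frac12,\frac12]$.

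**Lemma 10.** There is a subspace $V\subset\mathbb R^{[N]\times S}$, of dimension at most $n^{o(1)}$, such that every $\xi$ outside a set of $\sigma$-measure $O(L^{-4})$ satisfies
$$\|x(\xi)\|^2\le L^9,\qquad\operatorname{dist}(x(\xi),V)^2\le L^{-5}.\tag{2.6}$$

*Proof.* Let $V_1$ be the space of vectors $(\langle w_{i\beta},v\rangle)_{i,\beta}$ with $v\in\mathcal E'$. Then $\dim V_1\le\dim\mathcal E'$. If $w_{i\beta}'$ is the projection of $w_{i\beta}$ onto $\mathcal E'$, then $(\widehat{w'_{i\beta}}(\xi))_{i,\beta}\in V_1\otimes\mathbb C$ for every $\xi$.

When $\hat g(\xi)\ne0$, put $z_{i\beta}(\xi)=\hat w_{i\beta}(\xi)/\hat g(\xi)$. Parseval's identity and Lemma 9 give
$$\sum_\xi\sigma(\xi)\|z(\xi)\|^2\ll L^4,\qquad\sum_\xi\sigma(\xi)\operatorname{dist}(z(\xi),V_1\otimes\mathbb C)^2\le L^{-10}.$$
Let $z'$ be the projection of $z=z(\xi)$ onto $V_1\otimes\mathbb C$. By Markov's inequality, outside a set of $\sigma$-measure $O(L^{-4})$ we have
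$$\|z\|^2\le L^8,\qquad\|z-z'\|^2\le L^{-6}.$$
Fix such a $\xi$, and write $x=x(\xi)$.

The density $f_{i\beta}$ is the translate of $f_{i0}$ by $a^i\beta$. Taking Fourier transforms of the square roots gives
$$1+z_{i\beta}=e(x_{i\beta})(1+z_{i0}).$$
It follows that
$$2\pi x_{i\beta}=\operatorname{Im}(z_{i\beta}-z_{i0})+O\big(\psi(z_{i\beta})+\psi(z_{i0})\big).\tag{2.7}$$
Indeed, if $|z_{i\beta}|,|z_{i0}|\le\frac12$, this is the Taylor expansion of the logarithm. Otherwise the error term dominates both of the other terms. In particular, $\|x\|^2\ll L^8$.

Let $B$ be the set of $i$ such that, for some $\beta$, the projection of the $(i,\beta)$ coordinate vector onto $V_1$ has squared norm greater than $L^{-22}$. These squared norms sum to $\dim V_1$, so $|B|\le L^{22}\dim V_1$. For $i\notin B$ we have $|z_{i\beta}'|^2\le L^{-22}\|z\|^2$. By (2.5),
$$\sum_{i\notin B}\sum_\beta\psi(z_{i\beta})^2\ll\|z-z'\|^2+L^{-22}\|z\|^4\ll L^{-6}.$$

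Let $V$ be spanned by the coordinate vectors indexed by $B\times S$ and the vectors $(v_{i\beta}-v_{i0})_{i,\beta}$ with $v\in V_1$. This space does not depend on $\xi$. By (2.7), $\operatorname{dist}(x,V)^2\ll L^{-6}$. ∎

**Lemma 11.** For $0\le j<m$,
$$\sum_\xi|\sigma(\xi a^j)-\sigma(\xi)|\le4(L^3/m)^{1/2}.$$

*Proof.* If $U$ and $W$ are independent, then $H(U+W)-H(U)$ is the mean, over the values $w$ of $W$, of the divergence of the law of $U+w$ from that of $U+W$.

Apply this with $U+W=X_{[N+j]}$, first for $U=X_{[N]}$ and then for $U=X_{j+[N]}$. The latter has the law of $a^jX$. By (2.2) and (2.1), the square root of the density of $X_{[N+j]}$ is within $(L^3/m)^{1/2}$ in $L^2$ of a translate of $g$, and also of a translate of $g\circ a^{-j}$.

Translations preserve the moduli of Fourier coefficients. Hence
$$\sum_\xi\big(|\hat g(\xi)|-|\hat g(\xi a^j)|\big)^2\le4L^3/m .$$
The lemma follows by Cauchy–Schwarz. ∎

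### 2.4 Proof of Theorem 5

Call $\xi$ *good* if it satisfies (2.6). Call it *very good* if it is good and $\xi a^j$ is good for at least half of the $j\in[m]$. By Lemmas 10 and 11 and Markov's inequality, the very good characters have $\sigma$-measure $1-O(L^{-4})$.

We show that no nonzero character is very good. This gives $(\mathbb E\sqrt f)^2=\sigma(0)=1-O(L^{-4})$. Then (2.1) gives $\Delta(N)\ll L^{-2}$, which proves the theorem.

Suppose that $\xi\ne0$ is very good. Since $L^9\le m$, hypothesis (H2) provides dissociated good characters $\xi_1,\dots,\xi_s$ with $s\ge m/2$.

Let $Y$ be the random vector with entries $Y_{i\beta}=\mathbf 1_{b_i=\beta}-\mu(\beta)$. It is centred, its covariance is at most the identity, and $\|Y\|^2\le2N$. For suitable constants $c_j$,
$$\xi_j(X)=c_j+\langle x(\xi_j),Y\rangle\pmod1 .$$

Choose a $1/n$-net $\mathcal N$ of the ball of radius $\sqrt{2N}$ in $V$, with $|\mathcal N|\le\exp(n^{o(1)})$. Let $Y'\in\mathcal N$ be a point nearest to the projection of $Y$ onto $V$. By (2.6),
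$$\mathbb E\langle x(\xi_j),Y-Y'\rangle^2\le2L^{-5}+2L^9n^{-2}=o(1).$$
By Markov's inequality, with probability at least $\frac12$ the point $X$ lies in
$$\mathcal A=\bigcup_{v\in\mathcal N}\Big\{y\in G:\ \sum_{j=1}^s\cos2\pi\big(\xi_j(y)-c_j-\langle x(\xi_j),v\rangle\big)\ge\frac s2\Big\}.$$

On the other hand, $\mathcal A$ is very small. For $|c|\le1$ we have $e^{c/2}\le\cosh\frac12+c\sinh\frac12$. Multiplying these inequalities and using dissociativity, we obtain for any phases $\theta_j$
$$\mathbb E_{y\in G}\exp\Big(\frac12\sum_j\cos2\pi(\xi_j(y)-\theta_j)\Big)\le\big(\cosh\tfrac12\big)^s\le e^{s/8}.$$
Each set in the union therefore has density at most $e^{-s/8}$. Hence $|\mathcal A|/|G|\le e^{-s/9}$, and
$$D([N])\ge\mathbb P(X\in\mathcal A)\log\frac{|G|}{|\mathcal A|}-\log2\ge\frac m{36}-\log2 .$$
This contradicts $D([N])\le L^3$. ∎

## 3. Proofs of Theorems 1 and 2

In both cases $X_I$ is the image of a lift $Y_I$ under a homomorphism $\pi$.

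- For Theorem 1, take $Y_I=\sum_{i\in I}b_ix^i\in\mathbb F_q[x]$. Let $\pi$ be evaluation at $a$, and put $h=H(\mu)$.
- For Theorem 2, take $Y_I=\sum_{i\in I}a^ib_i\in\mathbb Z$. Let $\pi$ be reduction modulo $q$, let $h>0$ be given by (1.1), and let $\kappa$ be the least mass of an atom.

Implied constants depend on $\kappa$ in the first case, and on $a$ and $\mu$ in the second.

Let $\nu_I$ be the law of $Y_I$, and put $\Xi=-\log\nu_{[n]}(Y_{[n]})$. Then
$$hn\le\mathbb E\,\Xi\le(h+o(1))n,\qquad\mathbb P\big(|\Xi-\mathbb E\,\Xi|\ge\theta n\big)\ll\frac1{\theta^2n}\quad(\theta>0).\tag{3.1}$$
In the first case, $\Xi$ is a sum of bounded independent variables and $\mathbb E\,\Xi=hn$. In the second case, the bounds on the mean follow from subadditivity, and the tail bound is [EV, Theorem 2.1].

### 3.1 The entropy deficit

Let $L,\delta,m$ be as in Theorem 5, and let $I\subset[n]$ be a random set of density $1-2\delta$. Define $Y_I'$ using the same $I$ and an independent copy of the increments. Put
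$$c=\mathbb P\big(Y_I\ne Y_I',\ \pi(Y_I)=\pi(Y_I')\big),\qquad C_0=1+3\log(1/\kappa).$$

**Lemma 12.** If $n$ is large, $\log q\le(h-C_0\delta)n$ and $qc\le\exp(L^3/2)$, then (H1) holds.

*Proof.* Fix $I$. Let $c_I(y)$ be the $\nu_I$-measure of $\{y'\ne y:\pi(y')=\pi(y)\}$. Then
$$D(I)=\mathbb E\log\big(q\nu_I(Y_I)+qc_I(Y_I)\big)\le\mathbb E\log\big(1+q\nu_I(Y_I)\big)+\mathbb E\log\big(1+qc_I(Y_I)\big).$$
Average over $I$, and apply Jensen's inequality to the last term. This gives
$$D_n(1-2\delta)\le\log2+(\log q)\,\mathbb P\big(\nu_I(Y_I)>1/q\big)+\log(1+qc).$$

We have $\nu_{[n]}(Y_{[n]})\ge\kappa^{n-|I|}\nu_I(Y_I)$. So $\nu_I(Y_I)>1/q$ forces either $n-|I|>3\delta n$ or $\Xi<(h-\delta)n$. Each of these events has probability $O(1/(\delta^2n))$. Therefore
$$D_n(1-2\delta)\le L^3/2+O(\delta^{-2})\le L^3.\qquad∎$$

### 3.2 Proof of Theorem 1

Take $n=\lceil(1+C_1\ell^{-1/3})\log q/h\rceil$. Then $L=\ell+O(1)$. If $C_1$ is large enough, then $\log q\le(h-C_0\delta)n$.

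A nonzero polynomial $Y_I-Y_I'$ has at most $n$ roots. As in [BV], it follows that the sum of $c$ over all $a\in\mathbb F_q^\times$ is at most $n$. By Lemma 12, (H1) fails for at most $qn\exp(-L^3/2)$ multipliers.

For any polynomial $R=\sum_j\epsilon_jx^j$ with integer coefficients, $\sum_j\epsilon_j\,\xi a^j$ is the character $y\mapsto\xi(R(a)y)$. So (H2) holds unless $a$ is a root of a nonzero polynomial of degree less than $m$ with coefficients in $\{0,\pm1\}$. This excludes at most $m3^m=q^{o(1)}$ multipliers.

In total, at most $qe^{-\ell^3/3}$ multipliers are excluded. For all the others, Theorem 5 gives $T(1/\ell)\le n+\sqrt n+1$. This is the required upper bound.

The lower bound is the usual entropy bound, and it holds for every $a$. At time $\lfloor(1-\ell^{-1/3})\log q/h\rfloor$, estimate (3.1) gives
$$\Xi\le\big(1-\tfrac12\ell^{-1/3}\big)\log q$$
with probability $1-O(\ell^{2/3}/\log q)$. On this event the chain lies in a fixed set of size at most $q^{1-\ell^{-1/3}/2}$. Hence $\Delta>1-1/\ell$ at that time. ∎

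### 3.3 Proof of Theorem 2

The lower bound holds for all $q$. It follows from (3.1) as above, and is also [EV, Theorem 1.1(i)].

For the upper bound, let $Q$ be a large power of $2$, and consider the moduli $q\in(Q/2,Q]$ coprime to $a$. Put $\ell=\log\log Q$ and $n=\lceil(1+C_1\ell^{-1/3})\log Q/h\rceil$, with $C_1$ large.

*Hypothesis (H1).* Call $q$ *regular* if it has at most $2\ell$ prime factors, counted with multiplicity. All primes are regular. By the Hardy–Ramanujan theorem, so are all but $o(Q)$ of the integers up to $Q$.

A nonzero integer $Y_I-Y_I'$ has size $O(a^n)$, so it has $O(n)$ prime factors. It therefore has at most $O(n)^{2\ell}=\exp(O(L^2))$ regular divisors. Thus the sum of $c$ over all regular $q$ is at most $\exp(O(L^2))$. By Lemma 12, (H1) holds for all regular $q$, with at most
$$Q\exp\big(O(L^2)-L^3/2\big)=o(Q/\log Q)$$
exceptions.

*Hypothesis (H2).* This holds for every $q$ coprime to $a$. Let $\xi\neq0$ have order $q_1$, and suppose that $\xi,\dots,\xi a^{m-1}$ are not dissociated. Then $q_1$ divides a nontrivial sum $\sum_{j<m}\epsilon_ja^j$ with $\epsilon_j\in\{0,\pm1\}$. Such a sum is nonzero and has absolute value less than $a^m$. Hence $q_1<a^m$.

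Since $0\in S$ and $\gcd S=1$, we have $\theta=\xi(\beta)\ne0$ for some $\beta\in S$. As $a$ is coprime to $q_1$, we have $\|a^i\theta\|>a^{-m}$ for all $i$. Also, $\|a^{i+1}\theta\|=a\|a^i\theta\|$ whenever $\|a^i\theta\|<1/(2a)$. So among any $m$ consecutive indices, some $i$ satisfies $\|a^i\theta\|\ge1/(2a)$. Consequently
$$\sum_{i<n}\|a^i\theta\|^2\ge\frac{\lfloor n/m\rfloor}{4a^2}>m,$$
which proves (H2).

Let $\mathcal Q$ be the union, over all $Q$, of the moduli that satisfy (H1). Theorem 5 completes the proof. ∎

## 4. The lattice of relations

The determinant of a lattice is its covolume in its real span, and $\det\{0\}=1$. A lattice is *weakly stable* if all its sublattices have determinant at least $1$. We use three known results.

**(L1)** (Stuhler [St], Grayson [Gr].) Sublattices $W,W'$ of a lattice satisfy
$$\det(W+W')\det(W\cap W')\le\det W\det W' .$$

**(L2)** (The reverse Minkowski theorem [RS, Theorem 1.2].) If $\mathcal L\subset\mathbb R^n$ is weakly stable and $\tau=10(\log n+2)$, then
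$$\sum_{v\in\mathcal L\setminus\{0\}}e^{-\pi\tau^2\|v\|^2}\le\tfrac12 .$$

**(L3)** ([LRR, Theorem 1.2].) If the dual of a full-rank lattice $\Lambda\subset\mathbb R^n$ is weakly stable, then every point of $\mathbb R^n$ is within distance $O(\sqrt n)$ of $\Lambda$.

Statement (L3) is used only for Theorem 4. It also follows by combining the covering radius bound for stable lattices in [RS] with the slicing theorem [KL], and applying the result along the canonical filtration.

Let $a\in\mathbb F_p^\times$ have order $r$. Identify $\mathbb Z^n$ with the integer polynomials of degree less than $n$, and put
$$\Lambda_n=\{P\in\mathbb Z^n:\ P(a)=0\text{ in }\mathbb F_p\},\qquad\lambda=\max\Big(1,\frac{\log p}{\varphi(r)}\Big).$$
Thus $\det\Lambda_n=p$.

**Proposition 13.** There is a positive integer $n\ll\min(r,\log p/\mathfrak m_p)$ such that $e^\lambda\Lambda_n^*$ is weakly stable.

*Proof.* We begin with an observation about nonzero $Q\in\mathbb Z[x]$:
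$$Q(a)=0\text{ in }\mathbb F_p\ \text{ and }\ \deg Q<\min(\log p,\varphi(r))\quad\Longrightarrow\quad\log M(Q)\ge\mathfrak m_p.\tag{4.1}$$
If the conclusion failed, then $M(Q)=1$. By Kronecker's theorem, some cyclotomic factor $\Phi_j$ of $Q$ would then vanish at $a$. This forces $r\mid j$, and so $\deg Q\ge\varphi(j)\ge\varphi(r)$.

*Step 1: a canonical sublattice.* For a sublattice $W\subset\Lambda_n$, put
$$\gamma(W)=\log\det W-\lambda\operatorname{rank}W .$$
The minimum of $\gamma$ is attained, because $(\det W)^2$ is a positive integer. By (L1),
$$\gamma(W+W')+\gamma(W\cap W')\le\gamma(W)+\gamma(W').\tag{4.2}$$
So a sum of minimizers is a minimizer. Hence there is a minimizer $W_n$ containing all the others. By minimality, $W_n=\Lambda_n\cap\mathbb RW_n$.

It suffices to find $n$ with $W_n=\Lambda_n$. To see this, let $\Gamma\subset\Lambda_n^*$ be a primitive sublattice of rank $j$. Then $W=\Lambda_n\cap\Gamma^\perp$ has rank $n-j$, and $\det\Gamma=\det W/p$. The inequality $\gamma(W)\ge\gamma(\Lambda_n)$ says exactly that $\det\Gamma\ge e^{-\lambda j}$.

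*Step 2: consequences of $W_n\ne\Lambda_n$.* In this case $\gamma(W_n)<\gamma(\Lambda_n)$. Writing $k_n=n-\operatorname{rank}W_n$, this reads
$$\log\det W_n+\lambda k_n<\log p.\tag{4.3}$$
Since $\det W_n\ge1$, we get $k_n<\min(\log p,\varphi(r))$.

The index of $W_n$ in $\mathbb Z^n\cap\mathbb RW_n$ is $1$ or $p$. Index $p$ would give $\det W_n\ge p$, contrary to (4.3). Therefore
$$W_n=\mathbb Z^n\cap\mathbb RW_n.\tag{4.4}$$

*Step 3: $W_r=\Lambda_r$.* The cyclic shift is an isometry of $\Lambda_r$, so it preserves $W_r$. Thus $\mathbb QW_r$ is an ideal of $\mathbb Q[x]/(x^r-1)$. It is generated by a monic divisor $Q$ of $x^r-1$ of degree $k_r$. If $W_r\ne\Lambda_r$, then $Q\in W_r$ by (4.4). Since $M(Q)=1$, this contradicts (4.1).

*Step 4: compatibility with shifts.* Since $W_n\cap W_{n+1}\subset\Lambda_n$, we have $\gamma(W_n\cap W_{n+1})\ge\gamma(W_n)$. By (4.2), $\gamma(W_n+W_{n+1})\le\gamma(W_{n+1})$. Hence $W_n\subset W_{n+1}$.

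The same argument applies to $xW_n$, which minimizes $\gamma$ among the sublattices of $x\Lambda_n\subset\Lambda_{n+1}$. Thus
$$W_n+xW_n\subset W_{n+1}.\tag{4.5}$$

*Step 5: extracting one polynomial.* Put $n_1=\lceil(1+1/\mathfrak m_p)\log p\rceil$. Suppose that $W_n\ne\Lambda_n$ for every $n\in[n_1,2n_1]$.

Each of these $W_n$ is nonzero, because $k_n<\log p$. So $W_n+xW_n$ has larger rank than $W_n$, and (4.5) gives $k_{n+1}\le k_n$. The integers $k_n$ lie in $[0,n_1)$, so $k_{n+1}=k_n$ for some $n\in[n_1,2n_1)$. For this $n$, the space $U=\mathbb QW_n$ has dimension $s=n-k_n$ and satisfies
$$\dim(U+xU)=s+1 .$$

We claim that any such space has a basis $Q,xQ,\dots,x^{s-1}Q$. This is clear for $s=1$. For $s\ge2$, the space $U'=\{P\in U:xP\in U\}$ has dimension $s-1$, since $xU'=U\cap xU$. Also $U'\subsetneq U'+xU'\subset U$, so $U'+xU'=U$. The claim follows by induction.

Scale $Q$ to be a primitive integer polynomial. By (4.4) and Gauss's lemma, $Q,xQ,\dots,x^{s-1}Q$ is a basis of $W_n$. In particular, $Q(a)=0$ and $\deg Q\le n-s=k_n$. By (4.1), $\log M(Q)\ge\mathfrak m_p$.

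Each Gram–Schmidt vector of this basis has the form $RQ$ with $R\in\mathbb R[x]$ monic. Landau's inequality gives $\|RQ\|_2\ge M(RQ)\ge M(Q)$. Hence
$$\log\det W_n\ge s\,\mathfrak m_p\ge(n_1-\log p)\,\mathfrak m_p\ge\log p .$$
This contradicts (4.3). So $W_n=\Lambda_n$ for some $n\le2n_1$. Together with Step 3, this proves the proposition. ∎

## 5. Proofs of Theorems 3 and 4

### 5.1 The upper bound in Theorem 3

Take $n$ from Proposition 13. For $\xi\in\mathbb F_p^\times$, let $v_\xi\in(-\frac12,\frac12]^n$ be congruent to $(\xi a^i/p)_{i<n}$ modulo $\mathbb Z^n$. The $v_\xi$ are distinct nonzero vectors of $\Lambda_n^*$.

Let $\nu$ be the law of $b_0-b_1$, and put $\omega=1-\nu(0)=1-\|\mu\|_2^2$. As in [BV, §2], the inequality $\cos2\pi u\le1-8\|u\|_{\mathbb R/\mathbb Z}^2$ gives
$$|\mathbb E\,e(\xi b_0/p)|\le\exp\Big(-4\sum_{y\ne0}\nu(y)\,\|\xi y/p\|_{\mathbb R/\mathbb Z}^2\Big).$$
Split $Kn$ steps into $K$ blocks of length $n$. By Fourier inversion,
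$$\max_z\big|p\,\mathbb P(X_{[Kn]}=z)-1\big|\le\sum_{\xi\ne0}\exp\Big(-4\sum_{j<K}\sum_{y\ne0}\nu(y)\|v_{\xi ya^{jn}}\|^2\Big)\le\sum_{\xi\ne0}e^{-4K\omega\|v_\xi\|^2}.$$
The last step is Jensen's inequality with weights $\nu(y)/(K\omega)$. It uses that $\xi\mapsto\xi ya^{jn}$ permutes $\mathbb F_p^\times$.

Put $l=\lceil\log_2(1/\varepsilon)\rceil$ and $K=\lceil l\pi\tau^2e^{2\lambda}/(4\omega)\rceil$. By (L2), the last sum is at most
$$\Big(\sum_{\xi\ne0}e^{-\pi\tau^2\|e^\lambda v_\xi\|^2}\Big)^l\le2^{-l}\le\varepsilon .$$
Hence $T_\infty(\varepsilon)\le Kn$. Since $\tau\ll\log\log p$ and $e^{2\lambda}\le e^2p^{2/\varphi(r)}$, this proves (a). Dobrowolski's bound then gives the upper bound in (b). ∎

*Remark.* The recent preprint [LRR] proves (L2) with $\tau\ll\sqrt{\log 2n}$. With that input, the factor $(\log\log p)^2$ in Theorem 3(a) becomes $\log\log p$. For fixed $\mu$, Lehmer's conjecture then implies mixing in $O(\log p\log\log p)$ steps whenever $\varphi(r)\ge\log p$. By [CDG], this order is attained for $a=2$, $\mu$ uniform on $\{0,\pm1\}$, and $p$ a Mersenne prime.

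### 5.2 The lower bound in Theorem 3

Let $n=T(1/2)$ and $d=\varphi(r)$. The support at time $n$ has at least $p/2$ points, so $n\gg_\mu\log p$. This suffices when $d\ge\log p$. Assume from now on that $d<\log p$, so that $d\ll_\mu n$.

Let $\zeta$ be a primitive $r$-th root of unity. Give $\mathbb Z[\zeta]$ the Euclidean norm $\|y\|^2=\sum_\iota|\iota(y)|^2$, where $\iota$ runs over the complex embeddings. Its covolume is $\mathfrak d^{1/2}$, where $\mathfrak d$ is the absolute value of the discriminant. The formula for the cyclotomic discriminant and Mertens' estimate give
$$\mathfrak d^{1/d}=r\prod_{l\mid r,\ l\text{ prime}}l^{-1/(l-1)}\gg\frac r{\log3r}\gg\frac r{\log\log p}.$$

The chain at time $n$ is the image of $Y=\sum_{i<n}b_i\zeta^i$ under the homomorphism $\zeta\mapsto a$. We have $\mathbb E\|Y-\mathbb EY\|^2=dn\operatorname{Var}(b_0)$. So $Y$ lies in a fixed ball of radius $O_\mu(\sqrt{dn})$ with probability at least $\frac34$. Since $\Delta(n)\le\frac12$, this ball contains at least $p/4$ lattice points.

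The power basis consists of $d$ vectors of length $\sqrt d$. Hence the covering radius is at most $d/2\ll_\mu\sqrt{dn}$. The Voronoi cells of these $p/4$ points therefore lie in a ball of radius $O_\mu(\sqrt{dn})$. Comparing volumes gives
$$\tfrac14\,p\,\mathfrak d^{1/2}\le(C_\mu n)^{d/2}.$$
Thus $n\gg_\mu p^{2/d}\,r/\log\log p$. ∎

### 5.3 Proof of Theorem 4

*(1) implies (2).* If $\varphi(r)\ge\log p$, then $\lambda=1$. Under Lehmer's conjecture, Proposition 13 gives $n\ll\log p$. By (L3), every coset of $\Lambda_n$ in $\mathbb Z^n$ contains a vector $c$ with $\|c\|_2\ll\sqrt n$. Such a vector has $\|c\|_1\ll n$.

So every $y\in\mathbb F_p$ equals $\sum_{i<n}c_ia^i$ with $\sum_i|c_i|\ll n$. Horner's rule gives a path of length $O(n)$ from $0$ to $y$.

*(2) implies (1).* This direction follows the idea of [BV2]. Let $Q\in\mathbb Z[x]$ be irreducible of degree $d$, with $1<M(Q)<2$. A root $\alpha$ of $Q$ is an algebraic unit and is not a root of unity.

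By the prime ideal theorem, $Q$ has a root $a$ modulo $p$ for $\gg_Q x/\log x$ primes $p\le x$. Suppose the order $r$ of $a$ satisfies $\varphi(r)<\log p$. Then $r\le2\log^2x$, so $p$ divides the nonzero integer
$$\prod_{j\le2\log^2x}\operatorname{Norm}(\alpha^j-1).$$
This integer has only $O_Q(\log^4x)$ prime factors. Hence (2) applies to infinitely many pairs $(p,a)$ with $Q(a)=0$.

Fix such a pair, and put $R=\lceil C\log p\rceil$. Every vertex is within distance $R$ of $0$. It is therefore the image of an element $y=\sum_{|i|\le R}c_i\alpha^i\in\mathbb Z[\alpha]$ with $\sum_i|c_i|\le R$. For every embedding $\iota$,
$$|\iota(y)|\le R\max\big(|\iota(\alpha)|,|\iota(\alpha)|^{-1}\big)^R .$$
These bounds are all at least $1$. Since $\alpha$ is a unit, their product is $R^dM(Q)^{2R}$. Counting the points of the lattice $\mathbb Z[\alpha]$ that satisfy them gives
$$p\ll_QR^dM(Q)^{2R}.$$
Letting $p\to\infty$, we obtain $\log M(Q)\ge1/(2C)$. This is Lehmer's conjecture. ∎
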